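\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[ruled]{algorithm2e}
\usepackage{enumitem}
\setlist{nosep}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}[section]

\newcommand{\boldpar}[1]{\smallskip\noindent\textbf{#1.}}
\newcommand{\itpar}[1]{\smallskip\noindent\textit{#1.}}
\newcommand{\e}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\rev}{\mathtt{rev}}
\newcommand{\opt}{\mathtt{OPT}}
\newcommand{\reg}{\mathtt{Reg}}
\newcommand{\val}{\mathtt{val}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}

\title{Optimal No-Regret Algorithms for Multi-Item Mechanisms\\ with Correlated Values}
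\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A seller of several items maximizes her revenue by offering a menu of lotteries, and the right menu depends on values that she does not know. We determine how fast she can learn it when nothing is assumed about how the values of different items are related.

In each of $T$ rounds the seller offers a menu over $m$ items to a buyer whose values in $[0,1]^m$ are picked by an adversary. The benchmark is the best fixed truthful mechanism, with no limit on its menu size. Our main result is that for every $m\ge3$ and every $T$ the minimax regret is $\Theta(T^{1-1/m})$ for unit-demand buyers and $\Theta(m\,T^{1-1/m})$ for additive buyers. The hidden constants are absolute. For two items we get regret $O(\sqrt T\log T)$, which is optimal up to the logarithm. Earlier upper bounds had exponent about $1-\frac1{2m}$. Our algorithm builds on the tree of experts with good actions that Aggarwal, Fikioris, and Zhao use for bidding. We show that a single random price discount acts as a good action for all levels of the tree at once, and that it earns back the variance of the learner.

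The same regret is achievable when the seller observes only the payments. We also settle the sample complexity of the problem: for $m\ge3$, learning an arbitrarily correlated instance up to normalized error $\e$ takes $(\Theta(1)/\e)^m$ samples. The optimal learner solves one linear program and discounts its prices.
\end{abstract}

\section{Introduction}

Selling several items to one buyer is the basic problem of multi-dimensional mechanism design. Every truthful mechanism for it is a menu of priced lotteries. When the buyer's values are correlated across items, no short menu is adequate: already for two items, menus of bounded size cannot guarantee any positive fraction of the optimal revenue \cite{HN19}. A seller who learns from data and wants to compete with the optimal mechanism therefore faces an infinite-dimensional class, on which revenue is discontinuous.

In this paper we ask for the optimal rate of this learning problem. For one item the answer is classical: the regret is $\Theta(\sqrt T)$ and the sample complexity is $\tilde\Theta(\e^{-2})$ \cite{KL03,BH05,HMR18}. For $m$ correlated items, Dughmi, Han, and Nisan \cite{DHN14} showed that $2^{\Omega(m)}$ samples are necessary and that roughly $(1/\e)^{O(m)}$ suffice. The exponent has remained undetermined. For fixed $m$, the best published upper bounds that we know of are about $\e^{-2m}$ samples, which follows from \cite{HN25}, and regret $\tilde O(T^{1-1/(2m+O(1))})$ \cite{BB23}. We know of no lower bound with a worse dependence on $\e$ or $T$ than the single-item one.

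\boldpar{Our results and techniques}
We close both gaps. Our results cover buyers who want at most $H$ of the $m$ items, so that $H=1$ is a unit-demand buyer and $H=m$ is an additive one. We start with the online problem.

\begin{theorem}[Informal version of Theorems~\ref{thm:full} and~\ref{thm:lower}]
For all $m\ge3$ and $T\ge1$, the minimax regret against the best truthful mechanism is $\Theta(H\,T^{1-1/m})$, with absolute constants. The upper bound holds against an adaptive adversary and the lower bound holds for i.i.d.\ buyers. For $m=2$ the minimax regret is between $\Omega(\sqrt T)$ and $O(\sqrt T\log T)$.
\end{theorem}

The bound for $m\ge3$ is tight in $T$, $m$, and $H$ simultaneously. The bound for $m=2$ says that learning among all two-item mechanisms is, up to a logarithm, as easy as learning one price. The same exponent governs learning from samples.

\begin{theorem}[Informal version of Theorems~\ref{thm:samples} and~\ref{thm:samples-lower}]
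For $m\ge3$, the number of samples needed to come within $\e H$ of the optimal revenue with probability $1-\delta$, for every distribution on $[0,1]^m$, is
\[
 \big(\Theta(1)/\e\big)^m+\Theta\big(\e^{-2}\log(1/\delta)\big).
\]
For $m=2$ it is $\tilde\Theta(\e^{-2})$. The learner runs in time polynomial in $m$ and the number of samples.
\end{theorem}

Our starting point is the tree algorithm with which Aggarwal, Fikioris, and Zhao \cite{AFZ24}, following \cite{HZF+20}, learn Lipschitz bidding functions. Nearby bidding functions can have very different rewards. However, every cluster of them has a \emph{good action}, which in every round is at most $\Delta$ worse than each member of the cluster. A good action reduces the variance of a learner inside the cluster from $1$ to $\Delta$, and this offsets the growing number of clusters at fine scales. We carry this idea from bids to mechanisms, where it has to be strengthened.

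\boldpar{Main Technical Challenges}
The rough calculations in this part only explain the design. The proofs do not use them.

\itpar{Good Actions for Menus}
Call two menus $D$-close if they give every buyer the same utility up to $D$. Their revenues can be far apart, since a nearly indifferent buyer may switch from an expensive lottery to a cheap one. The standard repair is to discount all prices by a $\Delta=\sqrt D$ fraction \cite{BBHM08}. The discounted menu is then an $O(\Delta)$-good action for its cluster. Utility functions are convex, so about $\exp(\Delta^{-m})$ clusters suffice. Running Hedge over them gives regret $T\Delta+\sqrt{T\Delta^{-m}}$, which is $T^{1-1/(m+2)}$ at best. The tree algorithm improves this to $T\Delta+\sqrt{T\Delta^{1-m}}$, which is $T^{1-1/(m+1)}$. This is still not optimal.

\itpar{From Variance $\Delta$ to Variance $\Delta^2$}
The optimal rate needs variance about $\Delta^2$, as if revenue were Lipschitz. No single discount certifies this, so we use all of them. Suppose a menu earns $y$ less from some buyer than another member of its cluster. Then \emph{every} discount $s\gg D/y$ recovers most of that loss. If $s$ is drawn from a suitable heavy-tailed distribution, the recovered revenue is superlinear in $y$, while the expected discount stays tiny. The gains from different levels of the tree add up, and together they cover the second-order terms in the regret of the whole tree (Section~\ref{ssec:good}).

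\itpar{Dependence on the Dimension}
The usual entropy bounds for convex functions have unspecified dimension-dependent constants. We need those constants to be at most $C^m$, so that they disappear when we take an $m$-th root. We prove such a bound directly (Section~\ref{ssec:tree}).

\itpar{Lower Bounds}
We construct a distribution for which a strictly convex utility function is optimal. Given $T$ samples, a constant fraction of them can then be offered a personalized upgrade, each paying $\Omega(T^{-1/m})$ more. This bounds the regret from below. For the sample complexity we must also show that a learner cannot profit much from the few types she has seen. That step uses our own regret \emph{upper} bound.

\boldpar{Bandit Information}
For posted prices and for first-price bidding, bandit feedback raises the regret from $\sqrt T$ to at least $T^{2/3}$ \cite{KL03,AFZ24}. With menus of unrestricted size there is no such loss. In Section~\ref{sec:bandit} we match the full-information bound while observing only the payments.

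Two questions remain open. We do not know the right logarithmic factor for $m=2$. Also, our algorithm for adversarial buyers is not computationally efficient, since its tree has $\exp(O(T))$ leaves. For i.i.d.\ buyers, Section~\ref{sec:poly} gives the same regret in polynomial time.

\subsection{Related work}

The papers closest to ours are \cite{DHN14,BB23,HN25}. Dughmi, Han, and Nisan \cite{DHN14} study a unit-demand buyer with values in a bounded range, under multiplicative error. Besides the bounds above, they show that the empirically optimal menu can overfit badly on polynomially many samples. Balcan and Beyhaghi \cite{BB23} extend their discretization and give no-regret algorithms for menus of lotteries. They obtain $\tilde O(\ell\sqrt T)$ regret against menus of length $\ell$ (for fixed $m$), and the bound quoted above against all menus. Hart and Nisan \cite{HN25} prove that optimal revenue is $\frac12$-H\"older in the Wasserstein distance, and that a uniform discount transfers a mechanism between nearby distributions. For $m\ge3$ the empirical distribution of $n$ samples can be at Wasserstein distance of order $n^{-1/m}$, so their result gives error $n^{-1/(2m)}$. Our learner in Section~\ref{sec:poly} is the same procedure with a much smaller discount. Our contribution there is the analysis, which removes the square root.

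\noindent\textbf{Learning mechanisms under independence}: With independent items polynomially many samples suffice \cite{GW21,GHTZ21}, and tight bounds are known for unit-demand item pricing \cite{TW25}. Brustle, Cai, and Daskalakis \cite{BCD20} extend the polynomial bounds to graphical models. We assume no such structure.

\noindent\textbf{Chaining in online learning}: Algorithmic chaining was developed in \cite{GG15,CGGG17}. Good actions were introduced in \cite{HZF+20}, and \cite{AFZ24} extend them to constrained bidding with time-varying reward ranges. Di Gregorio, D\"utting, Fusco, and Schwiegelshohn \cite{DDFS26} use chaining for bilateral trade against a smooth adversary. The nested exponential weights in our algorithm are a known device (see \cite{MMRZ22}), as is the use of a quadratic offset to control an empirical process \cite{LRS15}.

\noindent\textbf{Discounts and menus}: The discounting argument is attributed to Nisan in \cite{BBHM08}; see also \cite{MP17}. For one item, Dai, Lin, and Slivkins \cite{DLS26} show that menus can make purchase feedback as informative as full feedback. Section~\ref{sec:bandit} is in the same spirit, but uses large menus.

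\section{Preliminaries}\label{sec:prelim}

There are $m\ge2$ items. A buyer has a type $v\in[0,1]^m$. A lottery is a vector $x$ of allocation probabilities from a feasible set $X$, and its value to the buyer is $\sum_i v_ix_i$. Utilities are quasi-linear.

\begin{assumption}\label{asmp}
$X$ is convex and compact, and $[0,H/m]^m\subseteq X\subseteq\{x\ge0:\sum_ix_i\le H\}$ for some $H>0$.
\end{assumption}

A buyer who wants at most $H$ items corresponds to $X=\{x\in[0,1]^m:\sum_ix_i\le H\}$, which satisfies the assumption. From now on we measure money in units of $H$ and multiply lotteries by $m/H$. Define
\[
 \ip yz=\frac1m\sum_{i}y_iz_i,\qquad \|y\|=\sqrt{\ip yy},\qquad S=\{x\ge0:\ip\one x\le1\}.
\]
After this rescaling the value of $x$ is $\ip vx\in[0,1]$, and $[0,1]^m\subseteq X\subseteq S$. Let $B$ be the unit ball of $\|\cdot\|$ and let $B_1=\{y:\frac1m\sum_i|y_i|\le1\}$. We will use
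\begin{equation}\label{eq:vol}
 [-1,1]^m\subseteq B\subseteq B_1,\qquad \mathrm{vol}(B_1)=\frac{(2m)^m}{m!}\le(2e)^m .
\end{equation}

A \emph{menu} is a compact set $M\subseteq X\times[0,1]$ of lottery--price pairs that contains $(0,0)$. The set of all menus is $\cM$. A buyer of type $v$ picks an option maximizing $\ip vx-p$, and we write $\rev(M,v)$ for the price he pays. Menus capture all truthful and individually rational mechanisms.\footnote{In such a mechanism type $0$ makes the smallest payment, which is at most $0$. Raising all payments until it equals $0$ preserves both properties, and leaves all payments in $[0,1]$. Now take the closure of the range and add $(0,0)$.} Ties are broken toward the higher price. This convention is immaterial, because the guarantees of our algorithms rest on Lemma~\ref{lem:discount}(ii), which holds for every rule.

\boldpar{Benchmark}
In round $t\in[T]$ the seller draws a menu $M_t$ and the adversary picks a type $v_t$. The adversary sees the history but not the current draw. With \emph{full information} the seller then observes $v_t$. With \emph{bandit information} she observes only the payment. Her regret is
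\[
 \reg=\sup_{M\in\cM}\sum_{t=1}^T\rev(M,v_t)-\sum_{t=1}^T\rev(M_t,v_t).
\]
For a distribution $P$ over types and a function $h$ we write $Ph=\E_{v\sim P}[h(v)]$, and we let $\opt(P)=\sup_MP\,\rev(M,\cdot)$. Our upper bounds are stated using the rate
\[
 \alpha(n)=n^{-1/m}\quad\text{if }m\ge3,\qquad\qquad \alpha(n)=n^{-1/2}\log_2(2n)\quad\text{if }m=2 .
\]
All constants, including those in $O(\cdot)$ and $\Omega(\cdot)$, are absolute. We use the inequalities of Hoeffding, Azuma, McDiarmid, and Efron--Stein in their standard forms \cite{BLM13}.

\boldpar{Discounts}
Let $u_M(v)=\max_{(x,p)\in M}\{\ip vx-p\}$. We compare menus through
\[
 \dist(M,M')=\sup_{v\in[0,2]^m}|u_M(v)-u_{M'}(v)|\le2 .
\]
For $s\in(0,\frac12]$, let $M^s=\{(x,(1-s)p):(x,p)\in M\}$ be the menu discounted by $s$, and define
\[
 F_s(M,v)=\frac{u_{M^s}(v)-u_M(v)}{s}.
\]
This is a smoothed version of revenue. The next lemma is the classical discounting argument in the form that we need.

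\begin{lemma}\label{lem:discount}
For all menus $M,M'$, all $v\in[0,1]^m$, and all $0<s\le s'\le\frac12$:
\begin{enumerate}[label=(\roman*)]
 \item $\rev(M,v)\le F_s(M,v)\le F_{s'}(M,v)\le1$;
 \item every option of $M^s$ that is optimal for $v$ costs at least $F_s(M,v)-s$;
 \item $|F_s(M,v)-F_s(M',v)|\le2\dist(M,M')/s$;
 \item $|F_s(M,v)-F_s(M,v')|\le2\max_i|v_i-v_i'|/s$ for all $v'\in[0,1]^m$.
\end{enumerate}
\end{lemma}

\section{Algorithm design with full information}\label{sec:full}

\subsection{Overview of the Algorithm Design}

This section proves our main upper bound.

\begin{theorem}\label{thm:full}
Under Assumption~\ref{asmp} there is a full-information algorithm with $\E[\reg]=O(T\alpha(T))$ against every adaptive adversary. Moreover, for every $\delta>0$, with probability at least $1-\delta$,
\[
 \reg\le O\big(T\alpha(T)\big)+\sqrt{2T\ln(1/\delta)} .
\]
\end{theorem}

The algorithm has three parts. In Section~\ref{ssec:tree} we arrange all menus in a tree whose nodes are clusters of nearby menus. Each menu gets a smoothed revenue $f$ and a variance term $V$, which measures how far it falls behind the best members of its clusters. In Section~\ref{ssec:good} we show that a randomly discounted menu earns about $f+V$. In Section~\ref{ssec:algo} we show that for exponential weights on the tree, the expected value of $f+V$ competes with the best $f$ in hindsight. The variance terms then cancel, so we never have to bound them. The proofs are in Appendix~\ref{app:full}.

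\subsection{A Tree of Menus}\label{ssec:tree}

The following lemma is a version of Bronshtein's entropy bound for convex functions \cite{Bro76,GS13}, with an explicit dependence on the dimension. As in the classical argument for convex bodies \cite{Dud74,Bro76}, we first pass to a smooth envelope.

\begin{lemma}\label{lem:tree}
There are finite partitions $\cP_0=\{\cM\},\cP_1,\cP_2,\dots$ of $\cM$, each refining the previous one, such that every cell of $\cP_k$ has diameter at most $D_k=12\cdot4^{-k}$ and $\ln|\cP_k|\le(60\cdot2^k)^m$.
\end{lemma}

We now fix the parameters for a horizon $n\ge240^m$. Here $n=T$, and in Section~\ref{sec:poly} $n$ is the number of samples. Let $K\ge1$ be the largest integer with $120\cdot2^K\le n^{1/m}$. The cells of $\cP_0,\dots,\cP_K$ form a tree, whose leaves are the cells of $\cP_K$. Set
\[
 a=2^{-K},\qquad \rho_k=2^{K-k},\qquad \eta_k=\frac{a\,\rho_k^{-\gamma}}{96D_k},\qquad
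 (\theta,\gamma,\Lambda)=\begin{cases}(1,\frac34,1)&\text{if }m\ge3,\\ (0,0,K)&\text{if }m=2.\end{cases}
\]
The number $a$ is the smallest discount that we use, and $\eta_k$ is the step size at level $k$. Note that $D_k=12a^2\rho_k^2$, $(120/a)^m\le n$, and $a\Lambda\le240\,\alpha(n)$. Since $\sum_{j\ge1}2^{-j/4}<6$,
\begin{equation}\label{eq:entropy}
 \sum_{k=0}^{K-1}\frac{\ln|\cP_{k+1}|}{\eta_k}\le1152\,a\Big(\frac{120}a\Big)^m\sum_{k=0}^{K-1}\rho_k^{2+\gamma-m}\le7000\,a\Lambda n .
\end{equation}

\subsection{Random Discounts as Good Actions}\label{ssec:good}

Let $f(M,v)=F_a(M,v)$, which is at least $\rev(M,v)$. Let $A_k(M)$ be the cell of $\cP_k$ that contains $M$. For a cell $A$, a menu $M$, and $0\le k\le K$, define
\[
 b(A,v)=\sup_{M'\in A}f(M',v),\qquad y_k(M,v)=b(A_k(M),v)-f(M,v),\qquad V(M,v)=\sum_{k=0}^{K-1}\eta_k\,y_k(M,v)^2 .
\]
The gap $y_k\in[0,1]$ is how much $M$ trails the best menu of its level-$k$ cell on type $v$. Every sufficiently large discount recovers most of this gap.

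\begin{lemma}\label{lem:gap}
For all $M$, $v$, $k\le K$, and $s\in[a,\frac12]$,
\[
 F_s(M,v)-f(M,v)\ge y_k(M,v)-\frac{2D_k}s .
\]
In particular $y_k\le2D_k/a$, and therefore $y_K\le24a$ and $\eta_ky_k\le\frac1{48}$.
\end{lemma}

Taking $s\approx\sqrt{D_k}$ in this lemma gives a good action in the sense of \cite{HZF+20,AFZ24}. We gain more by integrating over $s$. Let $Z$ have density $(1+\theta)a^{1+\theta}z^\theta$ on $[0,1/a]$, and let $\mu$ be the distribution of $s=\min\{1/Z,1/2\}$. The next lemma is the core of the paper.

\begin{lemma}\label{lem:good}
For every menu $M$ and every type $v$,
\[
 \E_{s\sim\mu}\big[F_s(M,v)-s\big]\ge f(M,v)+V(M,v)-7a\Lambda .
\]
\end{lemma}

By Lemma~\ref{lem:discount}(ii), the left-hand side is revenue that the seller really collects by offering $M^s$. For intuition, plot $F_{1/z}-f$ as a function of $z$. Lemma~\ref{lem:gap} says that for each $k$, a triangle of height $y_k$ and slope $-2D_k$ lies under this graph. The slopes are geometrically separated, so constant fractions of these triangles can be chosen disjoint. The area under the graph therefore pays for all levels together.

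\subsection{Tree Algorithm for Learning Menus}\label{ssec:algo}

Algorithm~\ref{alg} keeps a score for every node. The score of a leaf is the total smoothed revenue of a fixed representative. The score of an inner node is a soft maximum of the scores of its children. In each round the algorithm walks down the tree, and offers a random discount of the menu that it reaches.

\begin{algorithm}[t]
\DontPrintSemicolon
\caption{Tree algorithm with random discounts}\label{alg}
Fix a menu $M_L\in L$ for every leaf $L\in\cP_K$, and set $\Phi_0(A)=0$ for every node $A$\;
\For{$t\in[T]$}{
 Start at the root. From a node $A\in\cP_k$ with $k<K$, move to the child $A'$ with probability proportional to $\exp(\eta_k\Phi_{t-1}(A'))$. Let $L$ be the leaf reached and $q_t$ its distribution\;
 Draw $s\sim\mu$ independently, offer $M_L^s$, and observe $v_t$\;
 For every leaf $L'$, set $\Phi_t(L')=\Phi_{t-1}(L')+f(M_{L'},v_t)$\;
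 For $k=K-1,\dots,0$ and $A\in\cP_k$ with set of children $\mathcal C(A)$, set
 $\Phi_t(A)=\frac1{\eta_k}\ln\Big(\frac1{|\mathcal C(A)|}\sum_{A'\in\mathcal C(A)}\exp(\eta_k\Phi_t(A'))\Big)$\;
}
\end{algorithm}

\begin{lemma}\label{lem:nested}
For every sequence $v_1,\dots,v_T$, the distributions of Algorithm~\ref{alg} satisfy
\[
 \sum_{t=1}^T\E_{L\sim q_t}\big[f(M_L,v_t)+V(M_L,v_t)\big]\ge\max_{L\in\cP_K}\sum_{t=1}^Tf(M_L,v_t)-\sum_{k=0}^{K-1}\frac{\ln|\cP_{k+1}|}{\eta_k}.
\]
\end{lemma}

It is important that $V$ is evaluated at the algorithm's own leaf, and not at the benchmark. This is what lets us apply Lemma~\ref{lem:good}. Every menu $M$ lies in some leaf $L$, and then $f(M,v)\le f(M_L,v)+24a$ by Lemma~\ref{lem:gap}. Combining this with Lemmas~\ref{lem:good} and~\ref{lem:nested} and with \eqref{eq:entropy}, we get that for every sequence of types
\begin{equation}\label{eq:main}
 \sum_{t=1}^T\E_{L\sim q_t,\,s\sim\mu}\big[F_s(M_L,v_t)-s\big]\ge\sup_{M\in\cM}\sum_{t=1}^Tf(M,v_t)-7100\,a\Lambda T .
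\end{equation}
Theorem~\ref{thm:full} follows from \eqref{eq:main} and a concentration inequality.

\section{Regret lower bound}\label{sec:lower}

We now show that the exponent in Theorem~\ref{thm:full} cannot be improved, even for i.i.d.\ buyers from a known distribution.

\begin{theorem}\label{thm:lower}
Under Assumption~\ref{asmp} there is a distribution $P_0$ such that for every $T\ge1$, if $v_1,\dots,v_T$ are i.i.d.\ from $P_0$, then
\[
 \Gamma(T):=\E\Big[\sup_{M\in\cM}\sum_{t=1}^T\rev(M,v_t)\Big]-T\cdot\opt(P_0)\ge c_0T^{1-1/m},\qquad c_0=\frac{1}{2^{14}e}.
\]
Consequently every algorithm has $\E[\reg]\ge c_0T^{1-1/m}$.
\end{theorem}

Under $P_0$ a type is $v=rw$. The direction $w$ is uniform on $[\frac78,1]^m$. The scale $r\in[\frac14,\frac34]$ is independent of $w$ and has the equal-revenue distribution $\Pr[r\ge t]=\frac1{4t}$. The revenue of a menu then depends only on how it treats the two ends of each ray. We use the freedom in the middle to build an optimal menu whose utility function is strictly convex there. Strict convexity lets us tilt the option of an isolated sample without attracting any other sample. The full proof is in Appendix~\ref{app:lower}.

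\section{Bandit information}\label{sec:bandit}

In this section the seller sees only how much each buyer pays.

\begin{theorem}\label{thm:bandit}
The guarantees of Theorem~\ref{thm:full} can be achieved with bandit information, using only finite menus.
\end{theorem}

We blend the intended menu with a small multiple of a strictly truthful one, and give all options different prices. The payment then locates the type almost exactly.

\begin{lemma}\label{lem:reveal}
For every menu $M$ and every $\tau\in(0,\frac12]$ there is a finite menu $M'$ with the following properties, under any tie-breaking. Every type $v$ pays at least $\rev(M,v)-3\tau$. Any two types that make the same payment differ by at most $\tau$ in every coordinate.
\end{lemma}

Since \eqref{eq:main} holds for every sequence and involves only Lipschitz functions of the types, approximate types are enough to run Algorithm~\ref{alg}. The details are in Appendix~\ref{app:bandit}.

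\section{Polynomial time algorithm for stochastic buyers}\label{sec:poly}

Finally, suppose the seller has $n$ i.i.d.\ samples $v_1,\dots,v_n$ from an unknown distribution $P$ on $[0,1]^m$. Let $P_n$ be their empirical distribution.

\subsection{Sample Complexity Upper Bound}

The learner solves
\begin{equation}\label{eq:lp}
 \max\ \sum_{i=1}^np_i\quad\text{s.t.}\quad x_i\in X,\quad p_i\in[0,1],\quad \ip{v_i}{x_i}-p_i\ge\max\{0,\ip{v_i}{x_j}-p_j\}\quad\forall i,j .
\end{equation}
For a buyer who wants at most $H$ items, this is a linear program of size polynomial in $n$ and $m$. Let $\hat M$ consist of $(0,0)$ and the pairs $(x_i,p_i)$ of an optimal solution. The learner outputs $\hat M^a$, with $a=\Theta(n^{-1/m})$ as in Section~\ref{ssec:tree}. If $n<240^m$ it may output any menu. The tree appears only in the analysis.

\begin{theorem}\label{thm:samples}
For every $P$ and every $\delta\in(0,1)$, with probability at least $1-\delta$ the output has expected revenue at least
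\[
 \opt(P)-O\Big(\alpha(n)+\sqrt{\ln(2/\delta)/n}\Big).
\]
Hence for $\e\le\frac12$, error $\e$ is achieved with $(O(1)/\e)^m+O(\e^{-2}\ln(2/\delta))$ samples if $m\ge3$, and with $O(\e^{-2}(\ln^2(1/\e)+\ln(2/\delta)))$ samples if $m=2$.
\end{theorem}

The proof shows that a menu can overfit only as much as its empirical variance term allows. An empirically optimal menu cannot be improved on the sample by any discount, so by Lemma~\ref{lem:good} its empirical variance term is small.

This also gives an efficient online algorithm for i.i.d.\ buyers with full information: in each round, run the learner on the types seen so far. Integrating the tail bound, round $t+1$ earns $\opt(P)-O(\alpha(t))$ in expectation, and $\sum_{t<T}\alpha(t)=O(T\alpha(T))$. By Theorem~\ref{thm:full}, the best menu in hindsight earns at most $T\cdot\opt(P)+O(T\alpha(T))$ in expectation. The expected regret is therefore $O(T\alpha(T))$.

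\subsection{Sample Complexity Lower Bound}

\begin{theorem}\label{thm:samples-lower}
There are absolute constants $c,\e_0>0$ such that the following holds for all $\e\le\e_0$ and $\delta\le\frac18$. Suppose that for every $P$, a learner with $n$ samples outputs a menu with expected revenue at least $\opt(P)-\e$ with probability at least $1-\delta$. Then $n\ge(c/\e)^m$ and $n\ge c\,\e^{-2}\ln(1/\delta)$.
\end{theorem}

The hard instance is the uniform distribution on $N$ random types from $P_0$. By Theorem~\ref{thm:lower}, its optimal revenue is about $N^{-1/m}$ above $\opt(P_0)$. A learner gains nothing on the types she has not seen, and Theorem~\ref{thm:full} limits what she gains on the others. Both theorems of this section are proved in Appendix~\ref{app:poly}.

\appendix

\section{Deferred proof of Section~\ref{sec:prelim}}

\begin{proof}[Proof of Lemma~\ref{lem:discount}]
The function $s\mapsto u_{M^s}(v)=\max_{(x,p)\in M}\{\ip vx-p+sp\}$ is convex, so its difference quotient $F_s$ is non-decreasing in $s$. If $(x,p)$ is optimal for $v$ in $M$, then $u_{M^s}(v)\ge u_M(v)+sp$, so $F_s\ge p$.

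Now let $(x',(1-s)p')$ be any option of $M^s$ that is optimal for $v$. Then
\[
 u_M(v)\ge\ip v{x'}-p'=u_{M^s}(v)-sp',
\]
so $F_s\le p'\le1$. This completes (i). It also gives (ii), since $(1-s)p'\ge p'-s\ge F_s-s$.

For (iii), note that $u_{M^s}(v)=(1-s)\,u_M(v/(1-s))$ and that $v/(1-s)\in[0,2]^m$. For (iv), note that $|\ip{v-v'}x|\le\max_i|v_i-v_i'|$ for every $x\in S$.
\end{proof}

\section{Deferred proofs of Section~\ref{sec:full}}\label{app:full}

\subsection{Deferred proof of Section~\ref{ssec:tree}}

\begin{proof}[Proof of Lemma~\ref{lem:tree}]
For a menu $M$ and $z\in\R^m$, define the Moreau envelope
\[
 g_M(z)=\max_{(x,p)\in\conv M}\Big\{\ip zx-p-\tfrac12\|x\|^2\Big\}.
\]
It satisfies $0\le g_M(z)\le\frac12\|z\|^2$. We need two more properties.

First, $g_M$ is convex. So is $\frac12\|z\|^2-g_M(z)=\min_{(x,p)\in\conv M}\{\frac12\|z-x\|^2+p\}$, being a partial minimum of a jointly convex function over a convex set. Hence for every convex combination $z=\sum_i\lambda_iz_i$,
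\begin{equation}\label{eq:smooth}
 0\le\sum_i\lambda_ig_M(z_i)-g_M(z)\le\frac12\sum_i\lambda_i\|z_i-z\|^2 .
\end{equation}
Second, we have the identity
\[
 \ip zx-\tfrac12\|x\|^2-\tfrac12\|z-v\|^2=\ip vx-\tfrac12\|z-v-x\|^2 ,
\]
and $v+x\in3S$ whenever $v\in[0,2]^m$ and $x\in X$. Thus $u_M(v)=\max_{z\in3S}\{g_M(z)-\frac12\|z-v\|^2\}$ for such $v$, which implies
\begin{equation}\label{eq:envelope}
 \dist(M,M')\le\sup_{z\in3S}|g_M(z)-g_{M'}(z)| .
\end{equation}

For $k\ge1$ let $r_k=2^{1-k}$, and let $N_k$ be a maximal $r_k$-separated subset of $3S+3r_kB$. The balls of radius $r_k/2$ around its points have disjoint interiors and lie in $7B_1$. By \eqref{eq:vol} each of them has volume at least $r_k^m$, so
\[
 |N_k|\le(14e/r_k)^m\le(20\cdot2^k)^m .
\]

We claim that every $z\in3S+2r_kB$ is a convex combination of points of $N_k$ within distance $2r_k$ of $z$. If not, there is a unit vector $w$ with $\ip{y-z}w<0$ for all such points $y$. The point $z+r_kw$ lies in $3S+3r_kB$, so by maximality some $y\in N_k$ is within $r_k$ of it. This $y$ has $\|y-z\|\le2r_k$ and $\ip{y-z}w\ge0$, a contradiction.

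Define $\cP_k$ by splitting each cell of $\cP_{k-1}$ according to the integers $\lfloor g_M(y)/r_k^2\rfloor$, $y\in N_k$. If $M$ and $M'$ share a cell of $\cP_k$, then $|g_M-g_{M'}|\le r_k^2$ on $N_k$. By the claim and \eqref{eq:smooth},
\begin{equation}\label{eq:cell}
 |g_M-g_{M'}|\le r_k^2+2r_k^2=D_k\quad\text{on }3S+2r_kB .
\end{equation}
Together with \eqref{eq:envelope}, this gives the diameter bound for $k\ge1$. For $k=0$ it is trivial.

It remains to count cells. We have $N_{k+1}\subseteq3S+2r_kB$ and $D_k=12r_{k+1}^2$. So by \eqref{eq:cell}, within a cell of $\cP_k$ with $k\ge1$, each integer used at level $k+1$ takes at most $13$ values. At level $1$, every $y\in N_1$ has $\|y\|\le3\sqrt m+3\le6\sqrt m$, so each integer takes at most $18m+1$ values. Therefore
\[
 \ln|\cP_k|\le\ln(18m+1)\sum_{j=1}^k(20\cdot2^j)^m\le2\ln(18m+1)\,(20\cdot2^k)^m\le(60\cdot2^k)^m ,
\]
where we used $2\ln(18m+1)\le3^m$ for $m\ge2$.
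\end{proof}

\subsection{Deferred proofs of Section~\ref{ssec:good}}

\begin{proof}[Proof of Lemma~\ref{lem:gap}]
For every $M'\in A_k(M)$, parts (i) and (iii) of Lemma~\ref{lem:discount} give
\[
 f(M',v)\le F_s(M',v)\le F_s(M,v)+2D_k/s .
\]
Take the supremum over $M'$ and subtract $f(M,v)$. The remaining claims follow by setting $s=a$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:good}]
Fix $M$ and $v$ and drop them from the notation. Define $\psi(z)=F_{1/z}-f$ for $z\in[2,1/a]$, and $\psi(z)=1$ for $z\in[0,2)$. Then $\psi\ge0$. By Lemma~\ref{lem:gap} and $y_k\le1$,
\begin{equation}\label{eq:triangle}
 \psi(z)\ge y_k-2D_kz\qquad\text{for all }z\in[0,1/a]\text{ and all }k .
\end{equation}

We first bound the cost of the discount. If $Z\ge2$, then $F_s-s=f+\psi(Z)-1/Z$. If $Z<2$, then $F_s-s\ge f-\frac12\ge f+\psi(Z)-2$. The quantity
\[
 2\Pr[Z<2]+\E\big[Z^{-1}\mathbb{I}[Z\ge2]\big]
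\]
is at most $8a^2+2a\le6a$ when $\theta=1$. It equals $4a+a\ln\frac1{2a}\le5aK$ when $\theta=0$. In both cases
\begin{equation}\label{eq:cost}
 \E_{s\sim\mu}[F_s-s]\ge f+\E[\psi(Z)]-6a\Lambda .
\end{equation}

Next we show that the levels add up: for every $z\in[0,1/a]$,
\begin{equation}\label{eq:add}
 \psi(z)\ge\sum_{k=0}^{K-1}D_kz\cdot\mathbb{I}\Big[z\le\frac{y_k}{4D_k}\Big].
\end{equation}
If no indicator equals $1$, this follows from $\psi\ge0$. Otherwise let $j$ be the smallest index whose indicator equals $1$. Since the $D_k$ decrease geometrically, the sum is at most $2D_jz$. By the choice of $j$ we have $2D_jz\le y_j-2D_jz$, and this is at most $\psi(z)$ by \eqref{eq:triangle}.

Let $t_k=ay_k/D_k$, which lies in $[0,2]$ by Lemma~\ref{lem:gap}. The threshold in \eqref{eq:add} is $t_k/(4a)\le1/a$, so it lies in the support of $Z$. Integrating \eqref{eq:add} against the density of $Z$ gives
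\[
 \E[\psi(Z)]\ge\sum_{k=0}^{K-1}\frac{1+\theta}{2+\theta}\,a^{1+\theta}D_k\Big(\frac{t_k}{4a}\Big)^{2+\theta}\ge\frac1{96}\sum_{k=0}^{K-1}\frac{D_k}a\,t_k^{2+\theta}.
\]
On the other hand, by the definition of $\eta_k$,
\[
 V=\frac1{96}\sum_{k=0}^{K-1}\frac{D_k}a\,t_k^2\rho_k^{-\gamma}.
\]
For $m=2$ we have $\theta=\gamma=0$, so $V\le\E[\psi(Z)]$. For $m\ge3$ we use $t_k^2\rho_k^{-3/4}\le t_k^3+\rho_k^{-9/4}$ and $D_k/a=12a\rho_k^2$ to get
\[
 V\le\E[\psi(Z)]+\frac a8\sum_{k=0}^{K-1}\rho_k^{-1/4}\le\E[\psi(Z)]+a .
\]
Substituting into \eqref{eq:cost} finishes the proof.
\end{proof}

\subsection{Deferred proofs of Section~\ref{ssec:algo}}

\begin{proof}[Proof of Lemma~\ref{lem:nested}]
Fix a round $t$ and drop $v_t$ from the notation. Let $I(A)=\Phi_t(A)-\Phi_{t-1}(A)$. Write $\E_A$ for the expectation over the walk of round $t$ started at $A$. The first step of this walk is $A'$ and its last node is $L$. For a leaf, $I(L)=f(M_L)$. For $A\in\cP_k$ with $k<K$, the definition of the scores gives
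\[
 I(A)=\frac1{\eta_k}\ln\E_A\big[\exp(\eta_kI(A'))\big].
\]
This lies between $\E_A[I(A')]$ and $\max_{A'}I(A')$. By induction from the leaves,
\begin{equation}\label{eq:sandwich}
 \E_A[f(M_L)]\le I(A)\le b(A)\qquad\text{for every node }A .
\end{equation}

Fix $A\in\cP_k$ with $k<K$, and for a child $A'$ let $\ell(A')=b(A)-I(A')$. By \eqref{eq:sandwich} and $b(A')\le b(A)$,
\[
 0\le\ell(A')\le\E_{A'}[b(A)-f(M_L)]=\E_{A'}[y_k(M_L)] .
\]
We now use $e^{-x}\le1-x+x^2/2$ for $x\ge0$, then $\ln(1+x)\le x$, and then Jensen's inequality:
\begin{align*}
 I(A)&=b(A)+\frac1{\eta_k}\ln\E_A\big[e^{-\eta_k\ell(A')}\big]\\
 &\le b(A)-\E_A[\ell(A')]+\frac{\eta_k}2\E_A[\ell(A')^2]
 \;\le\;\E_A[I(A')]+\frac{\eta_k}2\E_A\big[y_k(M_L)^2\big].
\end{align*}
Applying this repeatedly from the root gives $I(\cM)\le\E_{L\sim q_t}[f(M_L)+\frac12V(M_L)]$. Since $V\ge0$ and $\Phi_0(\cM)=0$, summing over $t$ shows that the left-hand side of the lemma is at least $\Phi_T(\cM)$.

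Finally, $\Phi_T(A)\ge\Phi_T(A')-\ln|\cP_{k+1}|/\eta_k$ for every $A\in\cP_k$ and every child $A'$. Following the path from the root to the best leaf proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:full}]
If $T<240^m$, every algorithm has $\reg\le T\le240\,T\alpha(T)$. Otherwise run Algorithm~\ref{alg}. Let $R_t$ be the expected payment in round $t$, conditioned on the history and on $v_t$. By Lemma~\ref{lem:discount}(ii), $R_t$ is at least the $t$-th term on the left of \eqref{eq:main}. Since $f\ge\rev$, with probability $1$
\[
 \sup_{M\in\cM}\sum_t\rev(M,v_t)-\sum_tR_t\le7100\,a\Lambda T=O(T\alpha(T)).
\]
The differences between $R_t$ and the actual payments form a martingale difference sequence bounded by $1$. Taking expectations proves the first claim, and Azuma's inequality proves the second.
\end{proof}

\section{Deferred proof of Section~\ref{sec:lower}}\label{app:lower}

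Let $\val(v)=\max_{x\in X}\ip vx$. Since $\one\in X\subseteq S$, we have $\ip v\one\le\val(v)\le\max_iv_i$. Define
\[
 M_0=\{(0,0)\}\ \cup\ \big\{(x,\tfrac12):x\in X\big\}\ \cup\ \Big\{\big(\tfrac z2,\ \tfrac14\|z\|^2+\tfrac1{64}\big):z\in[0,1]^m\Big\}.
\]
Let $Q(v)=\frac14\|v\|^2-\frac1{64}$. The option indexed by $z$ gives type $v$ utility $Q(v)-\frac14\|v-z\|^2$. Hence $u_{M_0}(v)=\max\{0,\val(v)-\frac12,Q(v)\}$ on $[0,1]^m$.

\begin{lemma}\label{lem:base}
$M_0$ is an optimal menu for $P_0$.
\end{lemma}

\begin{proof}
Fix any menu $M$ and a direction $w$, and let $\varphi(t)=u_M(tw)$. This function is convex and Lipschitz. Wherever it is differentiable, type $tw$ pays $t\varphi'(t)-\varphi(t)$. Let $x$ be the lottery bought by type $\frac34w$. The scale $r$ has density $\frac1{4t^2}$ on $(\frac14,\frac34)$ and an atom of mass $\frac13$ at $\frac34$. So the expected payment given $w$ is
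\[
 \int_{1/4}^{3/4}\frac{t\varphi'(t)-\varphi(t)}{4t^2}\,dt+\frac13\Big(\frac34\ip wx-\varphi(\tfrac34)\Big)=\frac14\ip wx-\varphi(\tfrac14)\le\frac14\val(w),
\]
where we used that the integrand is the derivative of $\varphi(t)/(4t)$.

We check that $M_0$ achieves equality. At $v=\frac14w$ we have $Q(v)\le0$ and $\val(v)\le\frac14$, so $\varphi(\frac14)=0$. At $v=\frac34w$ we have $\val(v)-\frac12\ge\frac5{32}>\frac18\ge Q(v)$, so this type buys a lottery with $\ip wx=\val(w)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Write $v_t=r_tw_t$ and let $h=(2T)^{-1/m}/(64e)$. Let $J$ be the set of rounds $t$ such that $r_t\in[\frac13,\frac12]$ and $\|v_{t'}-v_t\|>h$ for all $t'\ne t$.

The first condition has probability $\frac14$. Given $r_{t'}$, the type $v_{t'}$ is uniform on a cube of side at least $\frac1{32}$. By \eqref{eq:vol}, it falls in any fixed ball of radius $h$ with probability at most $(64eh)^m=\frac1{2T}$. A union bound over $t'$ gives $\E|J|\ge T/8$.

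For $t\in J$ we have $\val(v_t)\le\frac12$ and $\|v_t\|\ge\ip{v_t}\one\ge\frac7{24}$, so $Q(v_t)>0$. In $M_0$, type $v_t$ therefore buys the option indexed by $z=v_t$. Let $M_1$ be $M_0$ together with the following upgrade for each $t\in J$:
\[
 \Big(\frac{v_t}2+\frac h4\one,\quad\frac14\|v_t\|^2+\frac1{64}+\frac h4\ip{v_t}\one\Big).
\]
Its lottery is in $[0,1]^m\subseteq X$ and its price is in $[0,1]$. It gives type $v$ utility
\[
 Q(v)-\frac14\|v-v_t\|^2+\frac h4\ip{v-v_t}\one .
\]
This equals $Q(v)$ at $v=v_t$. It is at most $Q(v)$ when $\|v-v_t\|>h$, by Cauchy--Schwarz and $\|\one\|=1$.

So $M_1$ and $M_0$ give the same utility to each of $v_1,\dots,v_T$. All previously optimal options remain optimal, and hence no payment decreases. For $t\in J$ the upgrade is optimal too, so the payment increases by at least $\frac h4\cdot\frac7{24}\ge\frac h{16}$. By Lemma~\ref{lem:base},
\[
 \Gamma(T)\ge\frac h{16}\,\E|J|\ge\frac{hT}{128}\ge c_0T^{1-1/m}.
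\]
The menu $M_t$ of any algorithm is independent of $v_t$, so it earns at most $\opt(P_0)$ in expectation. Thus $\E[\reg]\ge\Gamma(T)$.
\end{proof}

\section{Deferred proofs of Section~\ref{sec:bandit}}\label{app:bandit}

\begin{proof}[Proof of Lemma~\ref{lem:reveal}]
Define the menu
\[
 M_1=\Big\{\Big((1-\tau)x+\tau\frac z2,\ (1-\tau)p+\tau\frac{\|z\|^2}4\Big):(x,p)\in M,\ z\in[0,2]^m\Big\}.
\]
A buyer of type $w\in[0,2]^m$ optimizes $(x,p)$ and $z$ separately, and picks $z=w$. So
\[
 u_{M_1}(w)=(1-\tau)u_M(w)+\frac\tau4\|w\|^2\qquad\text{and}\qquad\rev(M_1,v)\ge\rev(M,v)-\tau .
\]
Let $\xi=\tau^3/(32m)$. Take a fine finite net of $M_1$ that contains $(0,0)$, and perturb the prices of its other options within $(0,1]$. This gives a finite menu $M_2$ with distinct prices and $\dist(M_1,M_2)\le\xi$. Let $M'=M_2^\tau$.

By Lemma~\ref{lem:discount}, the payment of type $v$ in $M'$ is at least
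\[
 F_\tau(M_2,v)-\tau\ge F_\tau(M_1,v)-\frac{2\xi}\tau-\tau\ge\rev(M,v)-3\tau .
\]

Suppose that $v$ and $v'$ make the same payment. Then they buy the same option. The corresponding option of $M_2$ is optimal for both $w=v/(1-\tau)$ and $w'=v'/(1-\tau)$, so $u_{M_2}$ is affine on the segment between them. Hence
\[
 \frac\tau{16}\|w-w'\|^2\le\frac{u_{M_1}(w)+u_{M_1}(w')}2-u_{M_1}\Big(\frac{w+w'}2\Big)\le2\xi .
\]
It follows that $\max_i|v_i-v_i'|\le\sqrt m\,\|w-w'\|\le\tau$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bandit}]
As before we may assume $T\ge240^m$. Let $\tau=a/T$. Run Algorithm~\ref{alg}, but replace each offered menu $M_L^s$ by the menu that Lemma~\ref{lem:reveal} assigns to it. Update the scores with any type $\hat v_t$ that is consistent with the observed payment.

The type $\hat v_t$ depends on the draw of round $t$. This is harmless, because \eqref{eq:main} is a deterministic statement about every sequence, and so it holds for the realized $\hat v_1,\dots,\hat v_T$. By Lemma~\ref{lem:discount}(iv), we have $|F_s(M,\hat v_t)-F_s(M,v_t)|\le2/T$ for every $M$ and every $s\ge a$. So \eqref{eq:main} holds for the true types, with the same distributions $q_t$ and an extra error of $4$.

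Conditioned on the history and on $v_t$, the expected payment in round $t$ is at least $\E_{L\sim q_t,s\sim\mu}[F_s(M_L,v_t)-s]-3\tau$. The proof of Theorem~\ref{thm:full} now applies, with at most $7$ additional regret.
\end{proof}

\section{Deferred proofs of Section~\ref{sec:poly}}\label{app:poly}

\begin{proof}[Proof of Theorem~\ref{thm:samples}]
The claim is trivial for $n<240^m$, so assume $n\ge240^m$. We write $f(M)$ for the function $f(M,\cdot)$, and similarly for $V$ and $\rev$. Define
\[
 G=\sup_{M\in\cM}\big\{P_nf(M)-Pf(M)-P_nV(M)\big\}.
\]
By Lemma~\ref{lem:discount}(iv) the functions involved are equicontinuous in $v$, so $G$ is measurable.

We first bound $\E[G]$. For $k<K$ let $\Delta_k(v)=b(A_k(M),v)-b(A_{k+1}(M),v)$. This function depends on $M$ only through the cell $A_{k+1}(M)$, and $0\le\Delta_k\le y_k$. Since $f=b(\cM,\cdot)-\sum_{k<K}\Delta_k-y_K$ and $0\le y_K\le24a$,
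\[
 P_nf(M)-Pf(M)-P_nV(M)\le(P_n-P)\,b(\cM,\cdot)+24a+\sum_{k=0}^{K-1}W_k(A_{k+1}(M)),
\]
where $W_k=(P-P_n)\Delta_k-\eta_kP_n\Delta_k^2$. The first term does not depend on $M$ and has mean zero.

By Lemma~\ref{lem:gap} we have $\eta_k\Delta_k\le\frac1{48}$, and $e^{-x-x^2}\le1-x$ for $x\in[0,\frac12]$. So for each fixed cell,
\[
 \E\big[e^{n\eta_kW_k}\big]=\Big(e^{\eta_kP\Delta_k}\,P\big[e^{-\eta_k\Delta_k-\eta_k^2\Delta_k^2}\big]\Big)^n\le\Big(e^{\eta_kP\Delta_k}(1-\eta_kP\Delta_k)\Big)^n\le1 .
\]
By Jensen's inequality, $\E[\max_{A\in\cP_{k+1}}W_k(A)]\le\ln|\cP_{k+1}|/(n\eta_k)$. Using \eqref{eq:entropy}, we get $\E[G]\le7024\,a\Lambda$.

Lemma~\ref{lem:good} implies $V\le1+7a\Lambda\le5$, so changing one sample changes $G$ by at most $6/n$. Let $\sigma=\sqrt{\ln(2/\delta)/(2n)}$, and fix a menu $M^*$ with $P\,\rev(M^*)\ge\opt(P)-a$. By the inequalities of McDiarmid and Hoeffding, with probability at least $1-\delta$,
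\begin{equation}\label{eq:event}
 G\le7024\,a\Lambda+6\sigma\qquad\text{and}\qquad P_n\rev(M^*)\ge\opt(P)-a-\sigma .
\end{equation}

The choices of the sampled types from any menu form a feasible solution of \eqref{eq:lp}, and in $\hat M$ type $v_i$ pays at least $p_i$. So $\hat M$ maximizes $P_n\rev$ over all menus, including its own discounts. By Lemmas~\ref{lem:good} and~\ref{lem:discount},
\[
 P_nf(\hat M)+P_nV(\hat M)-7a\Lambda\le\E_{s\sim\mu}\big[P_n\rev(\hat M^s)\big]\le P_n\rev(\hat M)\le P_nf(\hat M).
\]
Thus $P_nV(\hat M)\le7a\Lambda$. The expected revenue of $\hat M^a$ under $P$ is therefore at least
\[
 Pf(\hat M)-a\ge P_nf(\hat M)-G-8a\Lambda\ge P_n\rev(M^*)-G-8a\Lambda .
\]
On the event \eqref{eq:event} this is $\opt(P)-O(a\Lambda+\sigma)$, as claimed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:samples-lower}]
We start with the dependence on $\delta$, which is the standard single-item argument. Let $P_\pm$ put mass $\frac12\pm3\e$ on the type $\one$ and the rest on $\frac12\one$. Selling the lottery $\one$ at price $1$ or $\frac12$ shows that $\opt(P_+)\ge\frac12+3\e$ and $\opt(P_-)\ge\frac12$.

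Consider any menu. Suppose type $\frac12\one$ buys $x$, and let $\lambda=\ip\one x\in[0,1]$. This type pays at most $\lambda/2$. Type $\one$ could buy the same option, so he pays at most $1-\lambda/2$. The revenue under $P_\pm$ is therefore at most $\frac12\pm3\e(1-\lambda)$. The two losses are at least $3\e\lambda$ and $3\e(1-\lambda)$, so they cannot both be at most $\e$. The learner thus distinguishes coins of bias $\frac12\pm3\e$ with error probability at most $\delta$, which requires $\Omega(\e^{-2}\ln(1/\delta))$ samples. For $m=2$ this also proves the first bound.

Now let $m\ge3$. Applying Theorem~\ref{thm:full} to i.i.d.\ types from $P_0$, and using Theorem~\ref{thm:lower}, we get an absolute constant $C_1$ such that
\[
 c_0j^{1-1/m}\le\Gamma(j)\le C_1j^{1-1/m}\qquad\text{for all }j\ge0 .
\]
Fix an absolute constant $\beta\in(0,1]$ with $C_1\beta^{2/3}\le c_0/4$, and let $N=\lfloor(c_0/(4\e))^m\rfloor$. Choose $\e_0$ small enough that $N^{1/6}\ge120/c_0$. We show that the learner fails if $n\le\beta N$. This proves the theorem, because $\beta N\ge(c/\e)^m$ for a suitable absolute constant $c$.

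Draw $v_1,\dots,v_N$ i.i.d.\ from $P_0$, and let $P$ be the uniform distribution on them. The learner's samples are generated by $n$ independent uniform indices in $[N]$. Let $J$ be the set of these indices, and let $\tilde M$ be the learner's output. Define
\[
 Y_1=\sup_M\sum_{i=1}^N\rev(M,v_i),\qquad Y_2=\sup_M\sum_{i\in J}\rev(M,v_i),\qquad Y_3=\sum_{i\notin J}\rev(\tilde M,v_i).
\]
Then $N\cdot\opt(P)=Y_1$ and $N\cdot P\,\rev(\tilde M)\le Y_2+Y_3$. We bound the three terms separately.
\begin{itemize}
 \item $Y_1$ has mean at least $N\cdot\opt(P_0)+c_0N^{1-1/m}$.
 \item Given $J$, the mean of $Y_2$ is $|J|\cdot\opt(P_0)+\Gamma(|J|)\le|J|\cdot\opt(P_0)+\frac{c_0}4N^{1-1/m}$. Here we used $|J|\le\beta N$ and $1-\frac1m\ge\frac23$.
 \item Given $J$ and $\tilde M$, the types outside $J$ are still i.i.d.\ from $P_0$. So $Y_3$ has conditional mean at most $(N-|J|)\cdot\opt(P_0)$.
\end{itemize}
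Under the stated conditioning, each $Y_i$ is a function of at most $N$ independent types, and changing one type changes it by at most $1$. By the Efron--Stein inequality each has variance at most $N$. By Chebyshev's inequality, with probability at least $0.97$ all three are within $10\sqrt N$ of their means. In that case
\[
 N\big(\opt(P)-P\,\rev(\tilde M)\big)\ge\frac{3c_0}4N^{1-1/m}-30\sqrt N\ge\frac{c_0}2N^{1-1/m}\ge2\e N .
\]
The second inequality uses $N^{1/2-1/m}\ge N^{1/6}\ge120/c_0$, and the third uses the definition of $N$. By averaging, there is a fixed $P$ on which the learner loses at least $2\e$ with probability at least $0.97$.
\end{proof}

\end{document}
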